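\documentclass[11pt,a4paper]{amsart}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\title[Badly approximable forms]{Badly approximable forms and the critical rate in Oppenheim's conjecture}
\author{Claude}
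\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how small an indefinite quadratic form must become at integer points.
We prove that, for every \(n\geq3\), the forms in \(n\) variables with
\(\inf_{v\ne0}|v|^{n-2}|Q(v)|>0\) have full Hausdorff dimension. This extends
Jarn\'ik's theorem from binary forms to the setting of Oppenheim's conjecture,
and produces irrational ternary forms with \(|Q(v)|\geq c/|v|\) on all nonzero
integer vectors. The same holds for forms of every even degree. We also show
that the real polynomials of any given degree at least two with
\(\inf_q q\|f(q)\|>0\) have full dimension. The proofs remove the logarithmic
loss from the Peres--Schlag method when two parameters are free.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let \(Q\) be an indefinite ternary quadratic form that is not proportional to a
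rational form. Must the inequality
\[
|Q(v)|<\frac{c}{|v|},\qquad v\in\Z^3\setminus\{0\},
\]
have a solution for every \(c>0\)?

In geometric terms, \(Q=0\) is a conic in the projective plane, and a solution
is a rational point of height \(q\) at distance about \(cq^{-3}\) or less from
it. There are about \(q^3\) rational points of height comparable to \(q\), so a
random conic has about \(c\) solutions in each dyadic range of heights. We are
asking whether an irrational conic can escape in all these ranges at once.

For binary forms the corresponding question is classical. The form
\(x^2-\alpha^2y^2\) is bounded away from zero on nonzero integer vectors exactly
when \(\alpha\) is badly approximable, and Jarn\'ik~\cite{Jarnik} proved that
such numbers have full Hausdorff dimension; see Kleinbock and
Weiss~\cite{KleinbockWeiss} for a strengthening. In \(n\geq3\) variables,
Margulis~\cite{Margulis} proved Oppenheim's conjecture that every nondegenerate
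irrational indefinite form takes arbitrarily small values. For ternary forms,
effective versions were obtained by Lindenstrauss and Margulis~\cite{LM} and by
Lindenstrauss, Mohammadi, Wang and Yang~\cite{LMWY}.

The rate is understood for generic forms. The work of Bourgain~\cite{Bourgain},
Ghosh and Kelmer~\cite{GK}, Ghosh, Gorodnik and Nevo~\cite{GGN}, Athreya and
Margulis~\cite{AM}, and Kelmer and Yu~\cite{KY} identified \(|v|^{2-n}\) as the
critical size. Kleinbock and Skenderi~\cite{KS} then proved the analogue of
Khintchine's theorem, which implies that \(\liminf|v|^{n-2}|Q(v)|=0\) for almost
every indefinite form. These results leave the analogue of Jarn\'ik's theorem
open. For \(n\geq4\), algebraic exceptions are easy to write down:
multiplication by the Galois conjugate shows that
\(x_1^2+x_2^2+x_3^2-\sqrt2\,x_4^2\) is at least \(|v|^{-2}/\sqrt2\) in absolute
value. For \(n=3\) this argument misses the critical rate by a full power of
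\(|v|\), and we know of no earlier proof that an irrational exception exists.
The question is also a case of Mazur's problem~\cite{Mazur} on how closely
rational points can miss a curve; see~\cite{Huang,BD} for results that find
rational points near curves and manifolds.

A parallel problem concerns fractional parts. Write \(\|t\|\) for the distance
from \(t\) to \(\Z\). Zaharescu~\cite{Zaharescu} showed that
\(\|\alpha q^2\|<q^{-2/3+\varepsilon}\) has infinitely many solutions for every
\(\alpha\). Schmidt~\cite{Schmidt} asked whether
\(\liminf q\log q\,\|\alpha q^2\|\) always vanishes, and
Moshchevitin~\cite{Mosh} answered in the negative, for every nonconstant
polynomial in place of \(q^2\), by the method of Peres and Schlag~\cite{PS}. The
critical rate here is \(1/q\), and the extra logarithm is the characteristic
loss of that method. Moshchevitin's survey~\cite{MoshSurvey} discusses whether
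such logarithms can be removed, and raises the possibility that they are
necessary when arbitrary shifts are allowed.

We reach the critical rate for forms, and for polynomials with at least two
free coefficients.

\subsection{Main Results}\label{subsec:main}

The opening question leads to two broader ones:
\begin{itemize}
\item (Q1) How large is the set of exceptional forms, and does the answer depend
on the number of variables, the signature or the degree?
\item (Q2) Can the values of a nonlinear polynomial stay away from the integers
at the critical rate?
\end{itemize}

Let \(\FF_{n,d}\) be the vector space of real forms of degree \(d\) in \(n\)
variables, let \(|v|\) be the Euclidean norm, and put
\[
\Bad_{n,d}:=\Bigl\{F\in\FF_{n,d}:
\inf_{v\in\Z^n\setminus\{0\}}|v|^{n-d}|F(v)|>0\Bigr\}.
\]
Section~\ref{sec:forms} answers (Q1) for quadratic forms of every signature.

\begin{theorem}\label{intro:quadratic}
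Let \(n\geq3\). Every nonempty open set of indefinite quadratic forms in \(n\)
variables meets \(\Bad_{n,2}\) in a set of Hausdorff dimension \(n(n+1)/2\).
\end{theorem}

The multiples of rational forms lie on countably many lines, so the opening
question has a negative answer. In particular, no refinement of Margulis's
theorem can provide values of size \(o(|v|^{2-n})\) outside a set of forms of
less than full dimension. Our proof does not use the orthogonal group of the
form, and it applies in higher degree.

\begin{theorem}\label{intro:even}
Let \(n\geq3\), and let \(d\geq2\) be even. For every nonempty open set
\(\UU\subset\FF_{n,d}\),
\[
\dimH(\Bad_{n,d}\cap\UU)=\dim\FF_{n,d}.
\]
\end{theorem}

Section~\ref{sec:poly} treats (Q2). Two free coefficients suffice, and the
shifts may be arbitrary.

\begin{theorem}\label{intro:poly}
Let \(r>s\geq0\) be integers, and let \((\varphi_q)_{q\geq1}\) be any real
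sequence. The set of \((a,b)\in\R^2\) such that
\[
\inf_{q\geq1}\,q\,\|aq^r+bq^s+\varphi_q\|>0
\]
has Hausdorff dimension \(2\) in every nonempty open subset of \(\R^2\).
\end{theorem}

This includes \(\alpha q^2+\beta q\) and \(\alpha q^2+\gamma\). It does not
include the monomial \(\alpha q^2\), which has only one free coefficient.

All three theorems follow from a statement about lines in the plane, proved in
Section~\ref{sec:lines}. Its final step is the one-sided local lemma of Peres
and Schlag~\cite{PS}; compare the generalised Cantor sets of Badziahin and
Velani~\cite{BV}. The new step is a thinning procedure that prepares the lines
for that lemma. It uses averaging over projections, as in Kaufman's proof of
Marstrand's theorem~\cite{Kaufman}, and a splitting into high and low
frequencies of the kind used by Guth, Solomon and Wang~\cite{GSW}.

\section{Avoiding lines in the plane}\label{sec:lines}

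This section proves Theorem~\ref{thm:avoid}, which finds a set of nearly full
dimension avoiding a sequence of families of thin strips.

We construct the set by subdividing cells and discarding a proportion at most
\(\theta\) in each generation. If an obstacle has density \(p\) in every cell
\(k\) generations earlier, then it costs at most \(p(1-\theta)^{-k}\). In our
applications, the strips of generation \(j\) have a small constant density, but
we know this only for \(k\) comparable to \(j\). Used directly, that forces
\(p\ll1/j\), which is the logarithmic loss. We instead divide the strips into
classes, so that a class with delay \(k\) has density exponentially small in
\(k\). The costs are then summable, independently of \(j\).

\paragraph{Regular families.}

Fix an integer \(M\geq64\). Implied constants in this section depend only on
\(M\). A \emph{line} is an affine function \(\ell(y)=t_\ell+\sigma_\ell y\) with
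slope \(\sigma_\ell\in[0,1)\), pictured as the set \(\{x=\ell(y)\}\). Families of
lines are indexed, so repetitions are allowed. A \emph{scale} is a number
\(Y=T^M\), where \(T\geq2\) is a power of two. We attach to it
\[
\rho:=T^{-16},\qquad V:=YT^{-16},\qquad W:=YT^{-8}.
\]
For a second scale \(Y'\), the corresponding quantities are \(T',\rho',V',W'\).
Given a family \(\LL\) and a height \(y\), put
\[
\delta_y(\ell,\ell'):=|\ell(y)-\ell'(y)|+Y|\sigma_\ell-\sigma_{\ell'}|,
\qquad
\EE_y(\ell):=\sum_{\substack{\ell'\in\LL\setminus\{\ell\}\\ \delta_y(\ell,\ell')\leq W}}
\frac1{1+\delta_y(\ell,\ell')}.
\]

\begin{definition}\label{def:regular}
A finite family \(\LL\) is \emph{\((Y,D)\)-regular at height \(y_0\)} if the
following conditions hold.
\begin{itemize}
\item[(R1)] There is a measure \(m\) on \([0,1)\), with \(m(I)\leq D|I|^{1/2}\)
for every interval \(I\), such that
\[
\#\{\ell\in\LL:\sigma_\ell\in I,\ \ell(y_0)\in U\}\leq m(I)(|U|+2V)
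\]
for every dyadic interval \(I\) of length \(\rho\) and every interval \(U\).
\item[(R2)] \(\EE_{y_0}(\ell)\leq1/T\) for every \(\ell\in\LL\).
\end{itemize}
\end{definition}

Both conditions pass to subfamilies. The next lemma shows that they also pass
to much smaller scales, after few deletions and with only a small
\emph{additive} change in \(D\).

\begin{lemma}\label{lem:thin}
Let \(Y,Y'\) be scales with \(Y\geq(Y')^M\), and let \(D\leq1\). Suppose that
\(\LL\) is \((Y,D)\)-regular at a height \(y_0\) in an interval \(J\) of length
\(Y\). There is a measurable function \(h\geq0\) on \(J\) with
\[
\frac1Y\int_Jh(y)\,dy\ll\frac{\#\LL}{T'}
\]
such that, for each \(y\in J\), deleting at most \(h(y)\) lines leaves a family
that is \((Y',D+1/T')\)-regular at height \(y\).
\end{lemma}

\begin{proof}
Note that \(T\geq Y'\geq(T')^{64}\). Write \(\langle\cdot\rangle\) for the mean
over \(y\in J\). Between heights \(y_0\) and \(y\), lines whose slopes lie in one
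dyadic interval of length \(\rho\) move by at most \(\rho Y=V\) relative to one
another. Therefore
\begin{equation}\label{eq:count}
\#\{\ell:\sigma_\ell\in I,\ \ell(y)\in U\}\leq m(I)(|U|+3V),\qquad y\in J,
\end{equation}
whenever \(I\) is a union of such intervals. For an arbitrary interval \(I\) of
length at least \(\rho\), the left side is \(O(|I|^{1/2}(|U|+V))\).

For a fixed \(\ell\) and any \(\ell'\ne\ell\), write
\[
z(y):=\ell(y)-\ell'(y),\qquad
\Delta:=Y|\sigma_\ell-\sigma_{\ell'}|,\qquad
\delta:=|z(y_0)|+\Delta.
\]
Call \(\ell'\) \emph{near} if \(\delta\leq W\), and \emph{far} otherwise. By
(R2), a near line has \(\delta\geq T-1\). Hence
\begin{equation}\label{eq:near}
\delta>3W'\quad\text{for every }\ell',\qquad
\sum_{\ell'\text{ near}}\frac1\delta\leq\frac2T.
\end{equation}
Call \(\ell'\) \emph{slow} if \(\Delta\leq\delta/3\), and \emph{fast} otherwise.
As \(y\) crosses \(J\), the value \(z(y)\) crosses an interval of length
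\(\Delta\) at constant speed. Thus, for any integrable function \(\chi\),
\begin{equation}\label{eq:slowfast}
|z(y)|\geq\delta/3>W'\ \text{ on }J\ \text{ if \(\ell'\) is slow},\qquad
\langle|\chi(z)|\rangle\leq\frac{3\|\chi\|_1}{\delta}\ \text{ if \(\ell'\) is fast}.
\end{equation}

\emph{Restoring \textup{(R1)}.}
Let \(m'\) be \(m\) plus \(1/T'\) times Lebesgue measure on \([0,1)\). Then
\(m'(I)\leq(D+1/T')|I|^{1/2}\) for every interval. Put \(\eta:=\rho'/T'\) and
\(\phi_t:=t^{-1}1_{[-t/2,t/2)}\). For a dyadic interval \(I'\) of length
\(\rho'\), define
\[
f_y(x):=\sum_{\sigma_\ell\in I'}\phi_{V'}(x-\ell(y)),\qquad
\bar f_y(x):=\sum_{\sigma_\ell\in I'}\phi_W(x-\ell(y)).
\]
By \eqref{eq:count},
\(\bar f_y\leq m(I')+3T^{-8}\leq m(I')+\eta/2\).

Partition \(\R\) into consecutive intervals of length \(V'\). Among the lines
with slope in \(I'\) and with \(\ell(y)\) in a given one of these intervals, keep
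\(\lfloor m'(I')V'\rfloor\), or all of them if there are fewer. The remaining
lines satisfy (R1) for \(I'\) at scale \(Y'\) and height \(y\). Since
\(\eta V'\geq4\), we have \(\lfloor m'(I')V'\rfloor\geq(m(I')+3\eta/4)V'\).
Averaging over translates of the partition, we find one for which the number of
deleted lines is at most
\begin{equation}\label{eq:excess}
\int\bigl(f_y-m(I')-3\eta/4\bigr)_+\,dx
\leq\frac1\eta\int(f_y-\bar f_y)^2\,dx
=\frac1\eta\sum_{\sigma_\ell,\sigma_{\ell'}\in I'}g(\ell(y)-\ell'(y)).
\end{equation}
Here we used \(t\leq(t+\eta/4)^2/\eta\), and
\(g:=(\phi_{V'}-\phi_W)*(\phi_{V'}-\phi_W)\). This function is supported in
\([-W,W]\) and satisfies
\[
\int g=0,\qquad\|g\|_1\leq4,\qquad\|g\|_\infty\leq\frac1{V'},\qquad
|g(t)|\leq\frac2W\quad\text{for }|t|\geq V'.
\]

We fix \(\ell\) and bound the sum of \(|\langle g(z)\rangle|\) over all
\(\ell'\). The term \(\ell'=\ell\) is at most \(1/V'\). By \eqref{eq:slowfast}, a
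near line contributes at most \(12/\delta\), whether it is slow or fast. By
\eqref{eq:near}, the near lines together contribute \(O(1/T)\).

A far line with \(\Delta\leq W/3\) is slow. It contributes at most \(2/W\), and
nothing unless \(|z(y_0)|\leq2W\). By \eqref{eq:count}, there are
\(O((W/Y)^{1/2}W)\) such lines. Their total is \(O(T^{-4})\).

For a far line with \(\Delta>W/3\), we use the cancellation in \(g\). Its
primitive is bounded by \(4\) and vanishes outside \([-W,W]\). Therefore
\(|\langle g(z)\rangle|\leq8/\Delta\), and the mean is zero unless \(|z|\leq W\)
at an endpoint of \(J\). By \eqref{eq:count} at the two endpoints, there are
\(O((\Lambda/Y)^{1/2}W)\) such lines with \(\Lambda<\Delta\leq2\Lambda\).
Summing over \(\Lambda=2^iW/3\), \(i\geq0\), gives
\[
\sum_\Lambda\Bigl(\frac\Lambda Y\Bigr)^{1/2}\frac W\Lambda
\ll\Bigl(\frac WY\Bigr)^{1/2}=T^{-4}.
\]

Since \(T\geq V'\), the whole sum over \(\ell'\) is \(O(1/V')\). Let \(h_1(y)\)
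be the sum of the right side of \eqref{eq:excess} over all \(I'\). We have shown
that
\[
\langle h_1\rangle\ll\frac{\#\LL}{\eta V'}
=\frac{(T')^{33}}{Y'}\,\#\LL\leq\frac{\#\LL}{T'}.
\]

\emph{Restoring \textup{(R2)}.}
Let \(\EE'_y(\ell)\) be the sum in (R2) at scale \(Y'\) and height \(y\), taken
over the original family. The term of \(\ell'\) is at most \(\chi(z(y))\), where
\[
\chi(t):=\frac{1_{[-W',W']}(t)}{1+|t|},\qquad\|\chi\|_1\ll\log Y'.
\]
It vanishes unless \(\Delta\leq Y(T')^{-8}\). By \eqref{eq:slowfast}, slow lines
contribute nothing, and a fast line has mean contribution
\(O(\delta^{-1}\log Y')\). The near lines thus contribute
\(O(T^{-1}\log Y')\).

A fast far line has \(\Delta>W/3\) and \(|z(y_0)|<3\Delta\). By
\eqref{eq:count}, there are \(O((\Lambda/Y)^{1/2}\Lambda)\) of these with
\(\Lambda<\Delta\leq2\Lambda\), and they contribute
\(O((\Lambda/Y)^{1/2}\log Y')\). Summing over
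\(\Lambda=2^iW/3\leq Y(T')^{-8}\), we obtain
\[
\langle\EE'_y(\ell)\rangle\ll(T')^{-4}\log Y'\ll(T')^{-2}.
\]
Delete every line with \(\EE'_y(\ell)>1/T'\). Their number is at most
\(h_2(y):=T'\sum_\ell\EE'_y(\ell)\), and
\(\langle h_2\rangle\ll\#\LL/T'\). The function \(h:=h_1+h_2\) has the required
properties.
\end{proof}

\paragraph{Decomposing the shadow of a regular family.}

Fix powers of two \(A\geq B\geq2\). A \emph{block of depth \(k\)} is a closed
rectangle of the grid \(A^k\Z\times B^k\Z\). Blocks of depth zero are unit
squares. A line \emph{touches} a block if the block contains a point with
\(|x-\ell(y)|\leq1\). The \emph{shadow} of a family in a block is the union of
the unit squares of that block touched by its lines. A line touches at most five
unit squares in each row.

Let \(R\) be a block of depth \(k\), where \(k\) is a positive multiple of \(M\).
We call a family \emph{\(D\)-regular on \(R\)} if all its lines touch \(R\) and
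it is \((B^k,D)\)-regular at some height \(y_0\) of \(R\). The values
\(\ell(y_0)\) then lie in an interval of length \(A^k+2B^k+2\leq4A^k\), so (R1)
gives
\begin{equation}\label{eq:total}
\#\LL\leq6DA^k.
\end{equation}
In particular, the shadow of the family in \(R\) has area at most \(30D|R|\).

\begin{proposition}\label{prop:classes}
Let \(k_0\geq2M\) be a multiple of \(M\), and put \(k_i:=M^ik_0\). Let
\(K\geq k_1\) be a multiple of \(M\), and let \(s\) be the largest index with
\(k_{s+1}\leq K\). Suppose that \(\LL\) is \(D\)-regular on a block \(R\) of
depth \(K\), with \(D\leq B^{-k_0/M}\). Then its shadow in \(R\) is covered by
unions of unit squares \(E_0,\ldots,E_s\) such that
\[
|E_s|\ll B^{-k_s/M}|R|,\qquad
|E_i\cap P|\ll B^{-k_i/M}|P|
\]
for each \(i<s\) and each block \(P\subset R\) of depth \(k_{i+1}\).
\end{proposition}

\begin{proof}
We assign a regular family to every block in \(R\) of depth
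\(k_s,k_{s-1},\ldots,k_0\), in that order, starting from \(\LL\) on \(R\). At
depth \(k_i\) the regularity constant will increase by \(B^{-k_i/M}\). It
therefore never exceeds \(3B^{-k_0/M}\leq1\).

Suppose that a family has been assigned to a block \(P\), which is \(R\) if
\(i=s\) and has depth \(k_{i+1}\) otherwise. Let \(P\) have width \(X\) and
height \(Y\), and apply Lemma~\ref{lem:thin} with \(Y'=B^{k_i}\). Divide \(P\)
into horizontal bands of height \(Y'\). In each band choose a height \(y\) at
which \(h(y)\) is at most its mean over the band, and make the deletions given
by the lemma. To each block of depth \(k_i\) in the band, assign the remaining
lines that touch it. They form a regular family on that block.

Put into \(E_i\) the unit squares of each band touched by the lines deleted for
that band. One deleted line accounts for at most \(5Y'\) squares. By
\eqref{eq:total}, their total number in \(P\) is at most
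\[
5\int h(y)\,dy\ll\frac{YX}{T'}=B^{-k_i/M}|P|.
\]
Finally, add to \(E_0\) the shadow of the family assigned to each block of depth
\(k_0\). This has density at most \(90B^{-k_0/M}\) in that block, so the bound
for \(E_0\) is preserved.

If a line of \(\LL\) touches a unit square, it touches all the blocks containing
that square. Either it is deleted in passing to one of them, or it belongs to
the family of the last one. In both cases the square lies in some \(E_i\).
\end{proof}

\paragraph{The avoiding set and its dimension.}

We now work in a parameter plane with coordinates \((a,b)\). Let \(u\leq1\) be a
power of two. \emph{Frame \(j\)} is the coordinate system
\[
x=A^ja/u,\qquad y=B^jb/u.
\]
Its unit squares are the \emph{cells of generation \(j\)}. A block of depth
\(k\leq j\) in frame \(j\) is a cell of generation \(j-k\). For each \(j\geq1\),
let \(\LL_j\) be a family of lines in frame \(j\). Let \(\mathcal S\) be the set
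of points whose coordinates in frame \(j\) satisfy
\[
|x-\ell(y)|>1\quad\text{for every }\ell\in\LL_j
\]
for all sufficiently large \(j\). In the rest of this section, areas are
measured in the \((a,b)\)-plane.

\begin{theorem}\label{thm:avoid}
For \(\gamma,\varepsilon\in(0,1)\) there is \(D>0\), depending only on
\(A,B,M,\gamma,\varepsilon\), with the following property. Let \(R_0\) be a cell
of generation zero. Suppose that for each large \(j\) there is a multiple
\(K\geq\gamma j\) of \(M\) for which one of these conditions holds in frame
\(j\).
\begin{itemize}
\item[(i)] We have \(K\leq j\), and each block \(R\subset R_0\) of depth \(K\)
carries a \(D\)-regular family. The shadows of these families in their blocks
cover the shadow of \(\LL_j\) in \(R_0\), apart from a union \(G_j\) of cells of
generation \(j\) with \(|G_j|\leq2^{-\gamma j}\).
\item[(ii)] We have \(K\leq Mj\), the family \(\LL_j\) is invariant under integer
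translations of \((a,b)\), and for every block of depth \(K\) the lines of
\(\LL_j\) touching it are \(D\)-regular on it.
\end{itemize}
Then \(\dimH(\mathcal S\cap R_0)\geq2-\varepsilon\).
\end{theorem}

\begin{proof}
Let \(C\) be the implied constant of Proposition~\ref{prop:classes}, and put
\(\gamma':=\gamma/(2M^3)\). Choose \(\theta\in(0,1)\) with
\[
(1-\theta)^{-1}\leq2^{\min\{\varepsilon,\,\gamma'/2,\,1/(2M^2)\}}.
\]
Then choose \(k_0\), as in the proposition, so large that
\begin{equation}\label{eq:budget}
C\sum_{i\geq0}B^{-k_i/M}(1-\theta)^{-k_{i+1}}
\leq C\sum_{i\geq0}2^{-k_i/(2M)}\leq\frac\theta3.
\end{equation}
We take \(D:=B^{-k_0/M}\).

\emph{The obstacles.}
For large \(j\), apply the proposition in each block of depth \(K\), and let
\(E_{j,i}\) be the union of the resulting sets \(E_i\). The index \(s\) depends
on \(j\) and satisfies \(K/M^2<k_s\leq K/M\leq j\). Thus \(E_{j,s}\) has density
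at most \(C2^{-\gamma j/M^3}\) in each block of depth \(K\). In case (i), this
also bounds its area.

In case (ii), the blocks tile the plane, and their side lengths are powers of
two. Some square of the integer grid therefore meets \(E_{j,s}\) in area at most
\(C2^{-\gamma j/M^3}\). Translate all the sets \(E_{j,i}\) by the integer vector
that moves this square onto the one containing \(R_0\). This translation
preserves \(\LL_j\) and the cells of all nonnegative generations. Put
\(G_j:=\varnothing\) in this case.

In both cases, let \(G_j^*\) be the union of the cells of generation \(j\) in
\(R_0\) that lie in \(G_j\cup E_{j,s}\). For \(j\geq j_0\), say, the shadow of
\(\LL_j\) in \(R_0\) is covered by \(G_j^*\) and the sets \(E_{j,i}\) with
\(i<s\). Moreover, \(|G_j^*|\leq2^{-\gamma'j}\), and \(E_{j,i}\) has density at
most \(CB^{-k_i/M}\) in each cell of generation \(j-k_{i+1}\geq0\). Increasing
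\(j_0\), we may assume that
\begin{equation}\label{eq:G}
|G_j^*|\leq\tfrac13\theta(1-\theta)^ju^2,\qquad j\geq j_0.
\end{equation}

Suppose that \(\dimH(\mathcal S\cap R_0)<2-\varepsilon\). We treat an efficient
cover of this set as a further obstacle. For any \(\zeta>0\), it can be covered
by discs of diameters \(r_\nu\leq u/B\) with
\(\sum r_\nu^{2-\varepsilon}\leq\zeta\). Assign a disc to generation \(j\) if
\(uB^{-j-1}<r_\nu\leq uB^{-j}\). Let \(H_j\) be the union of the cells of
generation \(j\) that meet a disc assigned to \(j\). Each disc accounts for area
at most \(9u^2B^{-2j}\), so \(|H_j|\leq9B^2\zeta2^{-\varepsilon j}\). For small
\(\zeta\), therefore,
\begin{equation}\label{eq:H}
|H_j|\leq\tfrac13\theta(1-\theta)^ju^2,\qquad j\geq1.
\end{equation}

\emph{The selection.}
Put \(\Omega_0:=R_0\). Let \(\Omega_j\) be the union of the cells of generation
\(j\) in \(\Omega_{j-1}\) that do not belong to \(H_j\) and, if \(j\geq j_0\), do
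not belong to \(G_j^*\) or to any \(E_{j,i}\) with \(i<s\). We claim that
\[
|\Omega_j|\geq(1-\theta)|\Omega_{j-1}|,\qquad j\geq1.
\]
Assume this for all smaller indices. Then
\(|\Omega_{j-1}|\geq(1-\theta)^ju^2\), so by \eqref{eq:G} and \eqref{eq:H} each
of \(G_j^*\) and \(H_j\) removes a proportion at most \(\theta/3\). Since
\(\Omega_{j-k_{i+1}}\) is a union of cells of generation \(j-k_{i+1}\) and
contains \(\Omega_{j-1}\),
\[
|E_{j,i}\cap\Omega_{j-1}|
\leq CB^{-k_i/M}|\Omega_{j-k_{i+1}}|
\leq CB^{-k_i/M}(1-\theta)^{-k_{i+1}}|\Omega_{j-1}|.
\]
Summing over \(i\) and using \eqref{eq:budget} proves the claim.

The sets \(\Omega_j\) are nonempty, compact and nested, so they have a common
point. For every \(j\geq j_0\), this point lies in a cell that no line of
\(\LL_j\) touches. It therefore belongs to \(\mathcal S\cap R_0\). But it lies
in none of the discs, which is a contradiction.
\end{proof}

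\section{Varying the form \texorpdfstring{\(F\)}{F}}\label{sec:forms}

Here we prove Theorem~\ref{intro:even}, of which
Theorem~\ref{intro:quadratic} is the case \(d=2\). We slice the space of forms by
parallel planes. In each plane, the forms vanishing at a given integer vector
make up a line. Condition (R1) for these lines comes from a volume estimate.
Condition (R2) holds for all but a few lines, in almost every plane.

Fix \(n\geq3\) and an even \(d\geq2\). Write \(\FF:=\FF_{n,d}\), and let
\(\Sph\) be the unit sphere in \(\R^n\).

\subsection{The choice of planes}\label{subsec:planes}

Every nonempty open subset of \(\FF\) contains a form \(F_*\) for which \(0\) is
a regular value of \(F_*|_\Sph\). Indeed, by Sard's theorem it suffices to
subtract a suitable small multiple of \(|v|^d\). If \(F_*\) has no zero on
\(\Sph\), then all nearby forms are definite and belong to \(\Bad_{n,d}\). We may
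therefore assume that its zero set on \(\Sph\) is a nonempty compact manifold of
dimension \(n-2\geq1\).

\begin{lemma}\label{lem:volume}
There are a unit vector \(e\), a bounded open neighbourhood \(\UU\) of \(F_*\),
and constants \(C,\rho_0>0\) with the following property. Put
\(\sigma(w):=\langle w,e\rangle^2/2\) for \(w\in\Sph\). For each \(F\in\UU\) and
\(0<\rho\leq\rho_0\), there is a measure \(m_0\) on \([0,1)\), with
\(m_0(I)\leq C|I|^{1/2}\) for all intervals, such that
\[
\operatorname{vol}_\Sph\{w:\operatorname{dist}(\sigma(w),I)\leq\rho,\ F(w)\in U\}
\leq m_0(I)|U|
\]
for all intervals \(I\subset[0,1)\) of length \(\rho\) and
\(U\subset[-\rho,\rho]\).
\end{lemma}

\begin{proof}
Write \(Z_F:=\{w\in\Sph:F(w)=0\}\). For almost every \(e\), the function
\(\lambda(w)=\langle w,e\rangle\) is a Morse function on \(Z_{F_*}\) with \(0\)
as a regular value; see~\cite[Chapters~1 and~2]{GP}. Fix such an \(e\). At a
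critical point of \(\sigma=\lambda^2/2\) on \(Z_{F_*}\), either \(d\lambda=0\)
and the Hessian is a nonzero multiple of that of \(\lambda\), or \(\lambda=0\)
and the Hessian is \((d\lambda)^2\ne0\). Thus \(Z_{F_*}\) is covered by finitely
many coordinate boxes, in each of which the first or the second derivative of
\(\sigma\) in the first coordinate is bounded away from zero.

The same holds on \(Z_F\), uniformly for \(F\) in a small neighbourhood \(\UU\)
of \(F_*\). Let \(\nu\) be the image of surface measure on \(Z_F\) under
\(\sigma\). The elementary one-variable sublevel estimate, applied in the first
coordinate, gives \(\nu(I)\ll|I|^{1/2}\) for every interval.

After shrinking \(\UU\), the spherical gradient of \(F\) is bounded away from
zero on \(\{|F|\leq\rho_0\}\), for some \(\rho_0>0\). The flow of
\(\nabla F/|\nabla F|^2\) identifies this set with
\(Z_F\times[-\rho_0,\rho_0]\). It has bounded Jacobian and moves points by
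\(O(|t|)\) in time \(t\). The volume in the statement is therefore at most
\(C_1|U|\nu(I^+)\), where \(I^+\) is the \(C_1\rho\)-neighbourhood of \(I\) and
\(C_1\) is a constant. Let \(m_0\) have density
\[
C_1\rho^{-1}\nu\bigl([t-(C_1+1)\rho,\,t+(C_1+1)\rho]\bigr),\qquad t\in[0,1).
\]
Then \(m_0(I)\geq C_1\nu(I^+)\) when \(|I|=\rho\). Since \(m_0\) is bounded by a
constant times an average of translates of \(\nu\), it satisfies
\(m_0(I)\ll|I|^{1/2}\) for all intervals.
\end{proof}

We may shrink \(\UU\) so that it lies in the given open set. From now on in this
section, implied constants may depend on \(n,d,e,\UU\), but not on \(j\) or
\(u\). Since \(d\) is even, \(|v|^d\) and
\(\langle v,e\rangle^2|v|^{d-2}\) are forms of degree \(d\). Choose a linear
complement \(\FF^\flat\) to their span, and write
\[
F(v)=F^\flat(v)+a|v|^d-\tfrac12b\langle v,e\rangle^2|v|^{d-2},
\qquad F^\flat\in\FF^\flat.
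\]
On the sphere, \(F(w)=F^\flat(w)+a-b\sigma(w)\). Shrinking once more, we assume
that \(\UU=\UU^\flat\times\UU'\), where \(\UU^\flat\subset\FF^\flat\) is an open
ball and \(\UU'\) is an open square in the \((a,b)\)-plane.

Take \(A=B=2^n\) and \(M=64n\). For \(N=2^j\), let \(\mathcal P_j\) contain one
of each pair \(\pm v\) of primitive integer vectors with \(N<|v|\leq2N\). We
write \(w=v/|v|\) and \(w'=v'/|v'|\). Given \(F^\flat\), let \(\LL_j\) consist of
the lines
\[
\ell_v(y):=\sigma(w)y-N^nF^\flat(w)/u,\qquad v\in\mathcal P_j.
\]
If \((a,b)\) has coordinates \((x,y)\) in frame \(j\), then
\begin{equation}\label{eq:dictionary}
x-\ell_v(y)=N^nF(w)/u.
\end{equation}
Let \(K\) be the largest multiple of \(M\) not exceeding \((1-1/(2n))j\), and use
the scale \(Y=B^K\asymp N^{n-1/2}\). For large \(j\), we have
\(j/2\leq K\leq j\) and
\begin{equation}\label{eq:sizes}
N^{1/80}\leq T\leq N^{1/64},\qquad\rho\geq N^{-1/4},\qquad V\gg N^{n-3/4}.
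\end{equation}

\subsection{Counting integer vectors}\label{subsec:counting}

\begin{lemma}\label{lem:R1}
Let \(F^\flat\in\UU^\flat\), and let \(R\subset\UU'\) be a block of depth \(K\)
in frame \(j\). If \(j\) is large in terms of \(u\), then the lines of \(\LL_j\)
touching \(R\) satisfy \textup{(R1)} at every height of \(R\), with \(D=O(u)\).
\end{lemma}

\begin{proof}
Let \((x_0,y_0)\in R\) correspond to \(F\in\UU\). If \(\ell_v\) touches \(R\),
then \(|x_0-\ell_v(y_0)|\leq3Y\), so \(|F(w)|\ll N^{-1/2}\) by
\eqref{eq:dictionary}. The condition \(\ell_v(y_0)\in U\) confines \(F(w)\) to an
interval of length \(u|U|N^{-n}\).

On the unit cube centred at \(v\), the direction changes by \(O(1/N)\), and so do
the values of \(\sigma\) and \(F\) at that direction. Consider the vectors
counted in (R1) for a dyadic interval \(I\). Their cubes are disjoint and lie in
the ball of radius \(3N\). The directions of points in these cubes lie in a set
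as in Lemma~\ref{lem:volume}, with an interval of values of length
\(u|U|N^{-n}+O(1/N)\). This interval can be taken inside \([-\rho,\rho]\), by
\eqref{eq:sizes}. The number of vectors is therefore
\[
\ll m_0(I)\bigl(u|U|+N^{n-1}\bigr)\ll u\,m_0(I)(|U|+2V),
\]
as soon as \(uV\geq N^{n-1}\).
\end{proof}

For (R2) we need to count pairs of nearly parallel vectors. Put
\(\vartheta(v,v'):=|w\wedge w'|\), the sine of the angle between them.

\begin{lemma}\label{lem:pairs}
For every \(r>0\), the number of pairs of distinct \(v,v'\in\mathcal P_j\) with
\(\vartheta(v,v')\leq r\) is \(O(N^{2n}r^{n-1})\).
\end{lemma}

\begin{proof}
After permuting coordinates, assume that \(|v_1|\geq|v|/\sqrt n\). Fix \(v_1\)
and \(v_1'\), in \(O(N^2)\) ways, and let \(g\) be their greatest common divisor.
The integers
\[
v_1v_i'-v_1'v_i,\qquad2\leq i\leq n,
\]
are multiples of \(g\) of absolute value at most \(H:=4rN^2\). They are not all
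zero, because \(v\) and \(v'\) are not parallel. Hence \(g\leq H\), and each of
them has at most \(3H/g\) possible values. A given value determines \(v_i\)
modulo \(v_1/g\). Since \(|v_i|\ll|v_1|\), it arises from \(O(g)\) pairs
\((v_i,v_i')\). The total is \(O(N^2H^{n-1})\).
\end{proof}

For \(F\in\UU\), let \(\EE(v,F)\) denote \(\EE_y(\ell_v)\), computed in the whole
family \(\LL_j\) at the height \(y\) corresponding to \(b\). It does not depend
on \(a\).

\begin{lemma}\label{lem:R2}
For large \(j\),
\[
\int_\UU\sum_{v\in\mathcal P_j}\EE(v,F)\,dF\ll N^nT^{-2}\log N.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dictionary},
\[
\delta_y(\ell_v,\ell_{v'})=N^n|F(w)-F(w')|/u+Y|\sigma(w)-\sigma(w')|.
\]
The linear functional \(F\mapsto F(w)-F(w')\) has norm \(\gg\vartheta(v,v')\). To
see this, let \(w^\perp\) be a unit vector orthogonal to \(w\) in the plane of
\(w,w'\). Test the functional on
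\(\langle\xi,w\rangle\langle\xi,w^\perp\rangle|\xi|^{d-2}\) if
\(\vartheta\leq1/2\), and on \(\langle\xi,w^\perp\rangle^2|\xi|^{d-2}\)
otherwise.

Since \(\UU\) is bounded, the image of Lebesgue measure on \(\UU\) under this
functional has density \(O(1/\vartheta)\). The term of the pair \((v,v')\)
therefore has integral \(O(\vartheta^{-1}N^{-n}\log N)\), and it vanishes unless
\(|\sigma(w)-\sigma(w')|\leq T^{-8}\).

It remains to show that the sum of \(1/\vartheta\) over these pairs is
\(O(N^{2n}T^{-2})\). For \(\vartheta\leq T^{-2}\), this follows from
Lemma~\ref{lem:pairs} by dyadic summation, because \(n\geq3\). For the other
pairs, \(1/\vartheta\leq T^2\). The set of \(w'\in\Sph\) with \(\sigma(w')\) in
an interval \(I\) has volume \(O(|I|^{1/2})\). Counting unit cubes as in
Lemma~\ref{lem:R1}, each \(v\) thus has \(O(N^nT^{-4})\) partners \(v'\). These
pairs also contribute \(O(N^{2n}T^{-2})\).
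\end{proof}

\subsection{Full dimension}\label{subsec:full}

To pass from the planes to the whole space, we use the following consequence
of~\cite[Theorem~7.7]{Mattila}. If \(E\subset\R^k\times\R^2\), and the fibres of
\(E\) have Hausdorff dimension at least \(t>0\) over a set of positive Lebesgue
measure in \(\R^k\), then
\begin{equation}\label{eq:slicing}
\dimH E\geq k+t.
\end{equation}

\begin{theorem}\label{thm:forms}
With \(\UU\) as above, \(\dimH(\Bad_{n,d}\cap\UU)=\dim\FF\).
\end{theorem}

\begin{proof}
Fix \(\varepsilon\in(0,1)\), and take \(D\) from Theorem~\ref{thm:avoid} with
\(\gamma=1/200\). Choose \(u\) so small that the constant in Lemma~\ref{lem:R1}
is at most \(D\), and that \(\UU'\) contains a cell \(R_0\) of generation zero.
Let \(J_0\) be the projection of \(R_0\) to the \(b\)-axis, and put
\[
\beta_j(F^\flat,b):=\#\{v\in\mathcal P_j:\EE(v,F)>1/T\}.
\]
Lemma~\ref{lem:R2} gives
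\[
\int_{\UU^\flat}\int_{J_0}\beta_j(F^\flat,b)\,db\,dF^\flat
\ll N^nT^{-1}\log N.
\]
By \eqref{eq:sizes}, Markov's inequality and the Borel--Cantelli lemma, almost
every \(F^\flat\in\UU^\flat\) satisfies
\begin{equation}\label{eq:few}
\int_{J_0}\beta_j(F^\flat,b)\,db\leq N^nT^{-1/2}
\quad\text{for all large }j.
\end{equation}
Fix such an \(F^\flat\).

In frame \(j\), divide \(R_0\) into horizontal bands of height \(Y\). In each
band choose a height \(y_0\) at which \(\beta_j\) is at most its mean over the
band, and discard the lines with \(\EE_{y_0}(\ell_v)>1/T\). For each block \(R\)
of depth \(K\) in the band, the remaining lines touching \(R\) satisfy (R2) at
\(y_0\). By Lemma~\ref{lem:R1}, they are \(D\)-regular on \(R\).

Let \(G_j\) be the union, over all bands, of the cells of generation \(j\) in the
band touched by its discarded lines. Each discarded line accounts for at most
\(5Y\) cells, each of area \(u^2N^{-2n}\). Thus \eqref{eq:few} and
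\eqref{eq:sizes} give
\[
|G_j|\leq5uN^{-n}\int_{J_0}\beta_j(F^\flat,b)\,db
\leq5T^{-1/2}\leq2^{-j/200}
\]
for large \(j\). Condition (i) of Theorem~\ref{thm:avoid} holds, and so
\(\dimH(\mathcal S\cap R_0)\geq2-\varepsilon\).

Remove from \(\mathcal S\cap R_0\) the countably many lines on which \(F\)
vanishes at a nonzero integer vector. This does not affect the dimension bound.
For a remaining form, \eqref{eq:dictionary} gives
\[
|F(v)|=|v|^d|F(w)|>u|v|^{d-n}
\]
for all but finitely many primitive \(v\). At the other primitive vectors
\(F(v)\ne0\). Replacing \(v\) by \(gv\), for an integer \(g\geq1\), multiplies
\(|v|^{n-d}|F(v)|\) by \(g^n\). Hence \(F\in\Bad_{n,d}\).

Almost every fibre of \(\Bad_{n,d}\) over \(\UU^\flat\) therefore meets \(\UU'\)
in dimension at least \(2-\varepsilon\). Apply \eqref{eq:slicing} and let
\(\varepsilon\downarrow0\).
\end{proof}

This proves Theorems~\ref{intro:quadratic} and~\ref{intro:even}. For \(n=3\) it
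has the following meaning for near misses of rational points.

\begin{example}\label{ex:curves}
Let \(d\) be even, and let \(F\in\Bad_{3,d}\) be indefinite. For a rational point
\((p_1/q,p_2/q)\) in a fixed bounded region, the vector \(v=(p_1,p_2,q)\) has
\(|v|\asymp q\), so
\[
|F(p_1/q,p_2/q,1)|=q^{-d}|F(v)|\gg_F q^{-3}.
\]
Since \(F(x,y,1)\) is Lipschitz on bounded sets, the point is at distance
\(\gg_F q^{-3}\) from the curve \(F(x,y,1)=0\). Thus, in every even degree, a
full-dimensional set of real plane curves is missed by all rational points at
the critical rate.
\end{example}

\section{Varying two coefficients of a polynomial}\label{sec:poly}

We turn to (Q2). The lines now come in periodic families with distinct slopes,
so regularity can be checked directly. The two coefficients act at different
scales, and we use rectangular cells.

\begin{theorem}\label{thm:poly}
Let \(r>s\geq0\) be integers, and let \((\varphi_q)\) be a real sequence. Every
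nonempty open subset of \(\R^2\) contains a set of Hausdorff dimension \(2\) of
pairs \((a,b)\) with
\[
\inf_{q\geq1}\,q\,\|aq^r-bq^s+\varphi_q\|>0.
\]
\end{theorem}

\begin{proof}
Implied constants depend only on \(r,s\). Take \(A=2^{r+1}\), \(B=2^{s+1}\),
\(M=64\) and \(u\leq2^{-r}\). For \(N=2^j\), let \(\LL_j\) consist of the lines
\[
aq^r-bq^s+\varphi_q=p,\qquad N<q\leq2N,\quad p\in\Z.
\]
This family is invariant under integer translations of \((a,b)\). In frame \(j\),
its lines are
\[
\ell_{p,q}(y)=P_q(p-\varphi_q)+\sigma_qy,\qquad
P_q:=\frac{N^{r+1}}{uq^r},\qquad\sigma_q:=\Bigl(\frac Nq\Bigr)^{r-s}.
\]
We have \(\sigma_q\in(0,1)\) and
\begin{equation}\label{eq:spacing}
N\leq2^{-r}N/u\leq P_q\leq N/u,\qquad
|\sigma_q-\sigma_{q'}|\gg|q-q'|/N.
\end{equation}
Let \(K\) be the largest multiple of \(64\) not exceeding \(2j/(s+1)\). For large
\(j\), we have \(j/(s+2)\leq K\leq2j\), and the scale \(Y=B^K\) satisfies
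\[
Y\asymp N^2,\qquad T\asymp N^{1/32},\qquad
\rho\asymp N^{-1/2},\qquad V\asymp N^{3/2}.
\]

We check regularity at an arbitrary height \(y_0\), for \(j\) large in terms of
\(u\). An interval of slopes of length \(\rho\) contains \(O(\rho N)\) of the
numbers \(\sigma_q\). For each \(q\), the number of \(p\) with
\(\ell_{p,q}(y_0)\in U\) is at most
\[
|U|/P_q+1\leq(|U|+V)/P_q\ll u(|U|+V)/N.
\]
Thus (R1) holds with \(m\) equal to \(O(u)\) times Lebesgue measure.

For (R2), fix \(\ell_{p,q}\). A denominator \(q'\) contributes only if
\(|\sigma_q-\sigma_{q'}|\leq T^{-8}\), which allows \(O(NT^{-8})\) values. For
each \(q'\), the numbers \(\ell_{p',q'}(y_0)\) form an arithmetic progression
with difference at least \(N\). If \(q'\ne q\), the two terms nearest to
\(\ell_{p,q}(y_0)\) contribute \(O(N/(Y|q-q'|))\), by \eqref{eq:spacing}. The
other terms contribute \(O(N^{-1}\log N)\), as do all the terms with \(q'=q\) and
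\(p'\ne p\). Therefore
\[
\EE_{y_0}(\ell_{p,q})\ll\bigl(N/Y+T^{-8}\bigr)\log N,
\]
and so \(\EE_{y_0}(\ell_{p,q})\leq1/T\) for large \(j\).

Given \(\varepsilon\in(0,1)\), take \(D\) from Theorem~\ref{thm:avoid} with
\(\gamma=1/(s+2)\). For small \(u\), condition (ii) of that theorem holds, and
the given open set contains a cell \(R_0\) of generation zero. Hence
\(\dimH(\mathcal S\cap R_0)\geq2-\varepsilon\). Every point of \(\mathcal S\)
satisfies
\[
\|aq^r-bq^s+\varphi_q\|>1/P_q\geq u/q
\]
for all large \(q\). Removing the countably many lines on which the left side
vanishes for some \(q\) makes the infimum positive. Finally, let
\(\varepsilon\downarrow0\).
\end{proof}

Changing the sign of \(b\) gives Theorem~\ref{intro:poly}. Since the shifts are
arbitrary, they can absorb the remaining coefficients of a polynomial.

\begin{corollary}\label{cor:poly}
For each \(r\geq2\), the set of \((\alpha_1,\ldots,\alpha_r)\in\R^r\) with
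\[
\inf_{q\geq1}\,q\,\|\alpha_rq^r+\cdots+\alpha_1q\|>0
\]
has Hausdorff dimension \(r\).
\end{corollary}

\begin{proof}
For each choice of \(\alpha_2,\ldots,\alpha_{r-1}\), apply
Theorem~\ref{intro:poly} with exponents \(r\) and \(1\), taking the other terms
as \(\varphi_q\). If \(r\geq3\), conclude by \eqref{eq:slicing}.
\end{proof}

\begin{example}\label{ex:squares}
The exponents \(2\) and \(0\) give a set of dimension two of pairs
\((\alpha,\gamma)\) with \(\inf_q q\|\alpha q^2+\gamma\|>0\). The exponents \(1\)
and \(0\), with \(\varphi_q=\alpha q^2\), show that for \emph{every} real
\(\alpha\) there are \(\beta,\gamma\) with
\[
\inf_{q\geq1}\,q\,\|\alpha q^2+\beta q+\gamma\|>0.
\]
\end{example}

The second parameter is essential to our argument. In Lemma~\ref{lem:thin},
changing the height moves the lines relative to one another, and this is what
restores regularity at the smaller scale. With one parameter there is no such
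motion, and we do not know whether \(\inf_q q\|\alpha q^2\|\) can be positive. We
have also left aside forms of odd degree, for which there is no definite form to
take the place of \(|v|^d\).

\end{document}
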